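\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbf{E}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}

\title{Non-reconstruction at Half the Degree and the\\ Half-Optimality of Local Algorithms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper, we study the reconstruction problem for labelled trees that arise as local limits of labelled random graphs. The reconstruction threshold has been computed only for special channels, and for a strongly asymmetric binary channel it is not given by the Kesten--Stigum bound. We prove a bound that holds for all models. Take any labelling of a sparse random graph, however it was found, and keep each edge with probability less than $1/2$. Then the resulting labelled tree has non-reconstruction. We deduce that every frequency of labels and of adjacent label pairs that can be attained on $G(n,2d/n)$ can be attained, up to an arbitrarily small error, by a local algorithm on $G(n,d/n)$. Thus the factor $2$ known for independent sets and colourings is the largest possible loss for any problem with finitely many labels and pairwise constraints. We also deduce that, for every reversible channel, the stochastic block model is detectable above twice the reconstruction threshold.
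\end{abstract}

\section{Introduction}

\subsection{Broadcasting Process and the Reconstruction Problem}

Let $\cC=\{1,\dots,q\}$ be a set of labels, and let $\mathbf M$ be a transition matrix on $\cC$ that is reversible with respect to a positive distribution $\pi$. In the broadcasting process on a rooted tree, the root label has law $\pi$, and each label is passed to the children through independent uses of $\mathbf M$. Reconstruction is solvable if the labels at depth $r$ retain information about the root as $r\to\infty$. For $q=2$ and $\pi_1\ne\pi_2$ this is the asymmetric binary channel.

We allow labellings that are not Markov. Fix a degree distribution with mean $D>0$ and all moments finite. The \emph{configuration model} with a given degree sequence is the multigraph obtained from a uniform matching of the half-edges. If the degrees converge to our distribution, it converges locally to the unimodular Galton--Watson tree. The \emph{local statistics} of a labelled graph are its law when rooted at a uniform vertex, and we use the local weak topology. Let $\nu$ be a law on labelled Galton--Watson trees.

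\begin{definition}
The law $\nu$ is \textup{\textbf{realizable}} if, along a sequence $n\to\infty$, there are degree sequences whose empirical laws and means converge to the given ones, and neighbourhoods $U_n$ shrinking to $\nu$, such that the configuration model has a labelling with local statistics in $U_n$ with probability at least $e^{-o(n)}$.
\end{definition}

A realizable law is unimodular, so it satisfies the mass transport principle of \citet{AL}. Order the children of each vertex at random. Deleting a typical edge leaves two labelled branches $L$ and $R$. Let $\cF^r$ be the $\sigma$-field generated by the shape of a branch and its labels at depth at least $r$.

\begin{definition}
A labelled tree has \textup{\textbf{non-reconstruction}} if the mutual information $I(\cF^r_L;\cF^r_R)$ tends to $0$ as $r\to\infty$.
\end{definition}

For a broadcasting process on a Poisson tree this implies the usual notion (Section~\ref{sec:sbm}). We write $\nu_t$ for the law of the labelled cluster of the root when each edge is kept independently with probability $t$.

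A \emph{local algorithm} labels each vertex by one fixed rule, which reads a neighbourhood of bounded radius together with independent random seeds placed on that neighbourhood.

\subsection{Background and Applications}

Reconstruction is solvable on the $d$-ary tree when $d\theta^2>1$, where $\theta$ is the second eigenvalue of $\mathbf M$ in modulus \citep{KS}. This bound is sharp for nearly symmetric binary channels \citep{BCMR}, and for the three-state and ferromagnetic four-state Potts channels \citep{OAa,OAb}. It is not sharp in general \citep{Mos}. For binary channels, \citet{LN} showed that it fails when $\pi_1\pi_2<1/6$, and they determined the threshold asymptotically for large degree. At a fixed degree, no formula is known in this regime.

Much of the interest in the threshold comes from random graphs. There it is predicted to mark the point where the solutions of a constraint problem split into clusters \citep{MM,KMRSZ}, and it is associated with the failure of simple algorithms \citep{AC}. Rigorous links with algorithms are known for particular models. The free Ising measure is a factor of i.i.d.\ exactly up to its reconstruction threshold \citep{Lyo,NSZ,OAc}, and \citet{GZ} relate non-reconstruction to the sampling of colourings.

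A factor $2$ recurs in this subject. The largest independent set of $G(n,d/n)$ has density $(2+o_d(1))\log d/d$ \citep{Fri}. Local algorithms reach half of this and no more \citep{GS,RV}. Similarly, $q$-colourings exist up to degree about $2q\log q$, while reconstruction starts at about $q\log q$ \citep{Sly}. These results rest on computations for each model at large degree. To our knowledge, no bound of this kind was known for general problems, with any constant in place of $2$.

For the stochastic block model, non-reconstruction on the tree is the standard way to rule out weak recovery \citep{MNS}. In the other direction there are first moment bounds \citep{BMNN}, a variational formula under a convexity condition \citep{CKPZ}, and general relations between recovery and detection \citep{MSS}.

\subsection{Main Results and Proof Sketch}

Our first result is a non-reconstruction theorem with no assumption on the model.

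\begin{theorem}\label{thm:nonrec}
If $\nu$ is realizable and $t<1/2$, then $\nu_t$ has non-reconstruction.
\end{theorem}

\begin{theorem}\label{thm:local}
If $\nu$ is realizable and $t\le1/2$, then there are local algorithms whose outputs on the unlabelled tree underlying $\nu_t$ converge in law to $\nu_t$.
\end{theorem}

The \emph{frequencies} of a labelling $\sigma$ are the empirical law of $\sigma_v$ over vertices and the empirical law of $(\sigma_v,\sigma_w)$ over directed edges. They determine the value of objectives such as cuts, bisections, colourings, independent sets and homomorphisms to a fixed graph.

\begin{theorem}\label{thm:half}
Let $d>0$, and let $\alpha$ and $\beta$ be laws on $\cC$ and $\cC^2$. Suppose that for every $\eps>0$, with probability not tending to $0$, the graph $G(n,2d/n)$ has a labelling with frequencies within $\eps$ of $(\alpha,\beta)$. Then for every $\eps>0$ there is a local algorithm that finds such a labelling of $G(n,d/n)$ with probability tending to $1$. The statement becomes false if $2$ is replaced by any smaller constant.
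\end{theorem}

The block model with channel $\mathbf M$ and degree $D$ has independent labels of law $\pi$, and joins vertices labelled $a$ and $a'$ with probability $DM_{aa'}/(\pi_{a'}n)$.

\begin{theorem}\label{thm:sbm}
Suppose that reconstruction is solvable for $\mathbf M$ on the Poisson$(d)$ tree, and let $D>2d$. Then the broadcasting process on the Poisson$(D)$ tree is not realizable. Moreover, some test accepts the block model of degree $D$ with probability tending to $1$, and accepts $G(n,D/n)$ with probability $e^{-\Omega(n)}$.
\end{theorem}

This covers assortative channels and channels with zero entries, as well as all asymmetric binary channels. The proofs are soft, and they give no bound on the radius of the algorithms.

The idea is as follows. Split the edges into open and closed ones, with mean degrees $s=tD$ and $D-s$, and let $b=\lim_r I(\cF^r_L;\cF^r_R)$ for $\nu_t$. Think of the information at infinity as the name of a cluster of labellings of the open graph. Naming the cluster costs at most $sb/2$ nats per vertex. A closed edge looks exactly like an open one, so the name also gives $b$ nats about each closed edge. The closed edges are independent of the open graph, so $(D-s)b/2\le sb/2$. Hence $b=0$ when $t<1/2$.

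The work lies in the bound $sb/2$, for which we must show that each cluster is large. First, we approximate the law conditioned on its tail by a Markov chain that is almost non-reconstructible. Second, we sample this chain by a local algorithm with nearly full entropy. Third, we compare this entropy with a first moment bound. Once $b=0$ is known, the same sampler proves Theorem~\ref{thm:local}.

Several ingredients come from earlier work. The first moment formula is that of \citet{Bow}, \citet{BC} and \citet{BBS}. For broadcasting processes, the quantity that we bound by $sb/2$ is the complexity of \citet{MM}. Sampling by inserting edges and repairing nearby labels appears in \citet{Eft}. The link between lifts and Bethe entropy is due to \citet{Von}, and a link between tail triviality and typical entropy to \citet{Shr}.

\section{Preliminaries}

\subsection{Notations}

Fix a realizable $\nu$ and $t\in(0,1)$, and put $s=tD$. Let $G_n$ be the configuration model conditioned on having a labelling with local statistics in $U_n$, and let $\sigma_n$ be such a labelling. Declare each edge open with probability $t$, and give each open edge an independent uniform \emph{mark} in $[0,1]$. Let $G^1$ consist of the set of open half-edges, their matching and the marks. Let $G^2$ be the matching of the closed half-edges.

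Without the conditioning, the two matchings are independent and uniform given the set of open half-edges. Call this reference law $Q$. Our conditioning gives
\begin{equation}\label{eq:KL}
\KL\big(\mathrm{law}(G^1,G^2)\,\big\|\,Q\big)=o(n).
\end{equation}

The graph $(G^1,\sigma_n)$ converges locally in probability to a tree $(T,o,\sigma)$ of law $\nu_t$. The \emph{shape} $T$ includes the marks, which also order the children. The branches $L,R$ at a typical edge of $T$ have a common law $P$, and their shapes are independent. Percolation is independent of the labels, so \emph{the open clusters at the two ends of a typical closed edge also have the joint law of $(L,R)$}.

Let $k$ be the degree of $o$, and let $B_1,\dots,B_k$ be its branches, in random order. We include in $B_i$ the mark of the edge joining it to $o$, and still write $P$ for its law. For any $h\ge0$,
\begin{equation}\label{eq:palm}
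\E\sum_{i=1}^k h(B_i,\ \text{the rest of the tree})=s\,\E h(L,R).
\end{equation}
For a $\sigma$-field $\mathcal A$ of a branch, define
\[
\cJ(\mathcal A)=I(\mathcal A_L;\mathcal A_R),\qquad
\cV(\mathcal A)=\E\,\KL\big(\mathrm{law}(\sigma_o,\mathcal A_1,\dots,\mathcal A_k\mid k)\,\big\|\,\mathrm{unif}\otimes P^{\otimes k}\big).
\]
Let $\cV_0(\mathcal A)\ge0$ be the same as $\cV(\mathcal A)$ with $\sigma_o$ omitted. Let $J$ and $V$ be the values of $\cJ$ and $\cV$ for the whole branch. The chain rule and \eqref{eq:palm} give $V\le\log q+sJ$. We will see that $J<\infty$, and we set
\[
f=\log q-V+\frac s2J .
\]
Recall that relative entropy is continuous along increasing $\sigma$-fields, and along decreasing ones when it is finite.

\subsection{Preparations}

Suppose that $2e$ half-edges carry types from a fixed finite set. For a symmetric law $p$ on pairs of types, let $I(p)$ be its mutual information. Stirling's formula gives two facts about a uniform matching.
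\begin{enumerate}
\item[(M1)] The matched pairs have empirical law $p$ with probability at most $\exp(-eI(p)+O(\log e))$.
\item[(M2)] If the types are ordered pairs with empirical law $p$, then every type $(x,y)$ is matched to a type $(y,x)$ with probability at most $\exp(-eH(p)+O(\log e))$.
\end{enumerate}

\begin{lemma}\label{lem:closed}
Let $W$ be a labelling generated from $(G^1,\sigma_n)$ and independent randomness. Give each vertex a type from a fixed finite set, as a function of $(G^1,W)$. If the empirical law of the pairs of types on closed edges tends to $p$ in probability, then
\[
I(W;\sigma_n\mid G^1)\ge n\,\frac{D-s}{2}\,I(p)-o(n).
\]
\end{lemma}

\begin{proof}
There are $n(D-s)/2+o(n)$ closed edges. Given $(G^1,W)$, the matching $G^2$ lies with high probability in a set whose uniform measure is bounded by (M1). Hence
\[
\E\,\KL\big(\mathrm{law}(G^2\mid G^1,W)\,\big\|\,\mathrm{unif}\big)\ge n(D-s)I(p)/2-o(n).
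\]
By \eqref{eq:KL}, the left side is $I(W;G^2\mid G^1)+o(n)$. Since $W$ is independent of $G^2$ given $(G^1,\sigma_n)$, this is at most $I(W;\sigma_n\mid G^1)+o(n)$.
\end{proof}

Take $W=\sigma_n$, and let the types run through finer and finer local functions. This gives $J\le2\log q/(D-s)$. So $J$, $V$ and $f$ are finite.

\begin{lemma}\label{lem:count}
For every $\eta>0$ there is a neighbourhood $U$ of $\nu_t$ with the following property. If the local statistics of $(G^1,W)$ lie in $U$ with probability tending to $1$, then $H(W\mid G^1)\le n(f+\eta)+o(n)$.
\end{lemma}

\begin{proof}
Let $X$ be the isomorphism class of a labelled branch, without marks, cut at depth $\ell$, in which each vertex with more than $\ell$ children is replaced by a leaf labelled $*$. It takes finitely many values. The marks are independent of the labels, so $\cV(X)\to V$ and $\cJ(X)\to J$ as $\ell\to\infty$.

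In a labelled graph, each half-edge has an incoming and an outgoing value of $X$, computed on the universal cover. The outgoing values at a vertex are determined by its label and its incoming values. Fix the set of open half-edges, and choose the label and incoming values at every vertex. The degrees are uniformly integrable, so the number of choices compatible with $U$ is at most
\[
\exp n\big(H(\sigma_o,X_1,\dots,X_k\mid k)+\eta'\big),
\]
where $\eta'\to0$ as $U$ shrinks. By (M2), a given choice is consistent with the open matching with $Q$-probability at most $\exp n(-\frac s2H(X_L,X_R)+\eta')$. By \eqref{eq:palm},
\[
H(\sigma_o,X_1,\dots,X_k\mid k)-\frac s2H(X_L,X_R)=\log q-\cV(X)+\frac s2\cJ(X).
\]
So for large $\ell$ and small $U$, the number $Z$ of labellings with statistics in $U$ satisfies $\E_QZ\le e^{n(f+\eta)}$. Here we exclude the sets of open half-edges with atypical degrees, which have vanishing probability.

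Conditioning on the likely event that $W$ is counted by $Z$ changes $H(W\mid G^1)$ by $o(n)$ and preserves \eqref{eq:KL}. The entropy is then at most $\E\log Z\le\log\E_QZ+o(n)$.
\end{proof}

\subsection{Conditioning on the Tail}

Let $\cS$ be the $\sigma$-field of the shape of a branch, and let $\cM=\bigcap_r\cF^r$. Then
\[
\cJ(\cS)=0,\qquad b:=\lim_{r\to\infty}\cJ(\cF^r)=\cJ(\cM).
\]
Here we used that intersections of decreasing $\sigma$-fields commute with products, modulo null sets of a product measure. Since $J$ and $V$ are finite, the joint laws of the branches at an edge or a vertex are absolutely continuous with respect to product measures. The same fact therefore shows that the tail $\sigma$-field of the whole tree is generated, modulo null sets, by the tails of these branches.

Throughout, $\cG$ denotes either $\cS$ or $\cM$. If $\cG=\cS$, let $\lambda$ be the conditional law of $\sigma$ given $T$. If $\cG=\cM$, let $\lambda$ be its conditional law given $T$ and the tail. In both cases $\lambda$ is an equivariant function of $(T,\sigma)$ that depends neither on the root nor on the marks. It can be computed by conditioning on $\cG_1,\dots,\cG_k$ at a vertex, or on $\cG_L,\cG_R$ at an edge. We write $H_\lambda$ and $I_\lambda$ for entropy and information under $\lambda$.

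Let $L_{\le r}$ and $L_{\ge r}$ denote the labels of $L$ at the indicated depths. The chain rule gives
\begin{equation}\label{eq:tail}
\E I_\lambda(L;R)\le J,\qquad \E I_\lambda(L_{\ge r};R_{\ge r})\le\cJ(\cF^r)-\cJ(\cG).
\end{equation}
So the last expectation tends to $0$ whenever $\cJ(\cG)=b$. This always holds for $\cG=\cM$, and it holds for $\cG=\cS$ if $b=0$.

\section{Markov Approximation}

\subsection{Block Entropies}

Fix an integer $m$ and a subtree $C$ of $T$. For $v\in C$, the \emph{block} $Y_v$ is the restriction of the labels to the ball of radius $m+1$ around $v$ in $C$. For an edge $e=vw$, let $Y_e$ be the common part of $Y_v$ and $Y_w$.

Let $\mu=\mu^m_C$ be the law of the Markov chain $(Y_v)_{v\in C}$ in which each block has its law under $\lambda$, and adjacent blocks agree on $Y_e$ and are independent given $Y_e$. The blocks glue to a labelling of $C$. If $C$ is finite, then
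\begin{equation}\label{eq:bethe}
H(\mu^m_C)=\sum_vH_\lambda(Y_v)-\sum_eH_\lambda(Y_e),
\end{equation}
and this is the largest entropy of any law with these block marginals.

For $u\in[0,1]$, let $T^u$ be the forest of edges with mark at most $u$. Take blocks in the components of $T^u$, and put
\[
F_m(u)=\E\Big[H_\lambda(Y_o)-\frac12\sum_{e\in T^u,\ e\ni o}H_\lambda(Y_e)\Big].
\]
Let $\cH^u$ be generated by $\cG$ and the labels on the $T^u$-component of the root of a branch. For a branch $B_i$ of $o$, let $\cZ^u$ be generated by $\cG$, the mark of the joining edge, and the labels connected to $o$ in $T^u$.

\begin{lemma}\label{lem:limit}
As $m\to\infty$, $F_m(u)$ converges to
\[
F(u)=\log q-\cV(\cZ^u)+\cV_0(\cG)+\frac{su}2\big[\cJ(\cH^u)-\cJ(\cG)\big].
\]
In particular, $F(1)\ge f-\frac s2\cJ(\cG)$.
\end{lemma}

\begin{proof}
Define $\cH^u_m$ and $\cZ^u_m$ in the same way, adding to $\cG$ only labels at depth at most $m$. Let $a$ be the entropy of the added labels in $\cH^u_m$ given $\cG$, under $P$. Comparing with the product laws and using \eqref{eq:palm}, we get
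\begin{align*}
\E H_\lambda(Y_o)&=\log q+sua-\cV(\cZ^u_m)+\cV_0(\cG),\\
\E H_\lambda(Y_e)&=2a-\cJ(\cH^u_m)+\cJ(\cG).
\end{align*}
The terms in $a$ cancel in $F_m(u)$. Now let $m\to\infty$.
\end{proof}

For a typical edge $e$ of $T$, let $L^u$ and $R^u$ be the components of its endpoints in $T^u-e$. Let $\Delta_m(e)$ be the decrease in \eqref{eq:bethe} when they are joined by $e$. Only finitely many terms change, so this makes sense for infinite components. Russo's formula and mass transport give
\begin{equation}\label{eq:russo}
-F_m'(u)=\frac s2\,\E\Delta_m(e).
\end{equation}
Let $\mu$ be the approximation on the joined component. Its restriction to $L^u$ has the block marginals of $\mu^m_{L^u}$, so it has no more entropy than $\mu^m_{L^u}$. The same holds for $R^u$. Therefore
\begin{equation}\label{eq:sandwich}
\Delta_m(e)\ge I_\mu(L^u;R^u)\ge I_\lambda(L^u_{\le m};R^u_{\le m})\ge0 .
\end{equation}
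For infinite components, apply this to deep truncations and pass to the limit. In particular, $F_m$ and $F$ are nonincreasing.

\subsection{The Derivative of the Entropy}

We next show that, for almost every $u$, the information gained simultaneously in different branches is additive to first order.

\begin{lemma}\label{lem:diag}
Let $\mathsf Q=\bigotimes_{i=0}^k\mathsf Q_i$, where each factor has a filtration indexed by $[0,1]$, and let $\KL(\mathsf P\|\mathsf Q)<\infty$. Let $K(u_0,\dots,u_k)$ be this divergence on the product of the $\sigma$-fields with indices $u_i$. For a dyadic interval $[u,u+\delta]$, put
\[
c=K((u+\delta)\mathbf 1)-K(u\mathbf 1)-\sum_{i=0}^k\big[K(u\mathbf 1+\delta\mathbf e_i)-K(u\mathbf 1)\big].
\]
Then the step function $c/\delta$ on $[0,1]$ tends to $0$ in measure as $\delta\to0$.
\end{lemma}

\begin{proof}
Let $\Lambda=d\mathsf P/d\mathsf Q$ and $\eps>0$. Choose $\widetilde{\mathsf P}=\widetilde\Lambda\mathsf Q$ with $\KL(\mathsf P\|\widetilde{\mathsf P})\le\eps$, where $\widetilde\Lambda>0$ is measurable for a product of finite partitions. To obtain it, take a conditional expectation of $\Lambda$ and mix it slightly with $1$. Subscripts on $\widetilde\Lambda$ denote conditional expectations under $\mathsf Q$.

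We have $K=\widetilde K+\E_{\mathsf P}\log\widetilde\Lambda_{u_0,\dots,u_k}$, where $\widetilde K$ is the divergence of $\mathsf P$ from $\widetilde{\mathsf P}$. Let $\kappa$ be the increment of $\widetilde K$ from $u\mathbf 1$ to $(u+\delta)\mathbf 1$. These increments sum to at most $\eps$. Since $\widetilde K$ is monotone, it contributes at most $(k+1)\kappa$ to $|c|$. The remaining contribution to $c$ is $\E_{\mathsf P}\zeta$, where
\[
\zeta=\log\widetilde\Lambda_{(u+\delta)\mathbf 1}+k\log\widetilde\Lambda_{u\mathbf 1}-\sum_i\log\widetilde\Lambda_{u\mathbf 1+\delta\mathbf e_i}.
\]
Let $\mathcal B$ be the product $\sigma$-field at $u\mathbf 1$. The variational formula for relative entropy and $\log x\le x-1$ give
\[
\pm\E_{\mathsf P}\zeta\le\kappa+\E_{\mathsf P}\,\E_{\mathsf Q}[g_\pm\mid\mathcal B],\qquad
g_\pm=\frac{\widetilde\Lambda_{(u+\delta)\mathbf 1}}{\widetilde\Lambda_{u\mathbf 1}}\,(e^{\pm\zeta}-1).
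\]

Let $\xi_i^u$ be the vector of conditional $\mathsf Q_i$-probabilities of the cells of the $i$th partition. It is a martingale. Given $\mathcal B$, its increments $x_i=\xi_i^{u+\delta}-\xi_i^u$ are independent and centred under $\mathsf Q$. The function $g_\pm$ is a smooth function of $(x_i)$, with derivatives bounded in terms of $\widetilde\Lambda$, and it vanishes when at most one $x_i$ is nonzero. By inclusion--exclusion it is a sum of terms, each vanishing on $\{x_i=0\}\cup\{x_j=0\}$ for some $i\ne j$. A second order Taylor expansion in each of $x_i$ and $x_j$ gives
\[
\big|\E_{\mathsf Q}[g_\pm\mid\mathcal B]\big|\le C\sum_{i\ne j}v_iv_j,\qquad v_i=\E_{\mathsf Q}\big[|x_i|^2\mid\mathcal B\big]\le1 .
\]
For any $A>1$,
\[
\E_{\mathsf P}[v_iv_j]\le A\,\E_{\mathsf Q}v_i\;\E_{\mathsf Q}v_j+\E_{\mathsf Q}[\Lambda\mathbf 1_{\Lambda>A}\,v_i].
\]
The first term is $O(\delta^2)$ at almost every point, because $u\mapsto\E_{\mathsf Q}|\xi_i^u|^2$ is monotone.

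For the second term, let $S$ be the sum of $v_i$ over all the intervals. Each tail of this sum has conditional expectation at most $1$. Hence $\E_{\mathsf Q}S^p\le p!$ and $\E_{\mathsf Q}e^{S/2}\le2$. Since $\Lambda S/4\le\Lambda\log\Lambda+e^{S/4}$, the second terms have a sum that tends to $0$ as $A\to\infty$, uniformly in $\delta$.

Thus $|c|/\delta$ is bounded by a function with arbitrarily small integral plus a function that tends to $0$ almost everywhere.
\end{proof}

\begin{lemma}\label{lem:deriv}
For almost every $u$, we have $-F'(u)=\frac s2\,\E I_\lambda(L^u;R^u)$.
\end{lemma}

\begin{proof}
Write $j(u,u')=I(\cH^u_L;\cH^{u'}_R)$, and use the argument $*$ when $\cH^u$ is replaced by $\cG$. Let $u'=u+\delta$. Lemma~\ref{lem:diag} at an edge gives
\[
j(u',u')-j(u,u)=2\big[j(u',u)-j(u,u)\big]+o(\delta).
\]
Here and below, $o(\delta)$ is meant in measure.

Next apply Lemma~\ref{lem:diag} at the root, given $k$, with a constant filtration for $\sigma_o$. The sum of $|c|$ over all intervals is at most
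\[
K(\mathbf 1)+\sum_i\E\big[\KL(\mathrm{law}(B_i\mid\text{the rest})\,\|\,P)\ \big|\ k\big].
\]
This has expectation at most $V+sJ$, so we may average over $k$. Using \eqref{eq:palm}, we obtain
\[
\cV(\cZ^{u'})-\cV(\cZ^u)=s\big[I(\cZ^{u'}_L;\cH^u_R)-I(\cZ^u_L;\cH^u_R)\big]+o(\delta).
\]
The mark of the joining edge is independent of everything else, so
\[
I(\cZ^{u'}_L;\cH^u_R)=u'j(u',u)+(1-u')j(*,u),
\]
and likewise with $u$ in place of $u'$. Substitute these identities into Lemma~\ref{lem:limit}. The terms $su[j(u',u)-j(u,u)]$ cancel, leaving
\[
\frac{F(u')-F(u)}{\delta}=-s\big[j(u',u)-j(*,u)\big]+\frac s2\big[j(u',u')-j(*,*)\big]+o(1).
\]
The function $j$ is monotone in both arguments, and $F$ is differentiable almost everywhere. Hence, for almost every $u$,
\[
-F'(u)=\frac s2\big[j(u,u)-2j(*,u)+j(*,*)\big].
\]
By the chain rule, the bracket is $I(\cH^u_L;\cH^u_R\mid\cG_L,\cG_R)=\E I_\lambda(L^u;R^u)$.
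\end{proof}

\subsection{An Almost Non-reconstructible Approximation}

\begin{proposition}\label{prop:markov}
Assume $\cJ(\cG)=b$. For almost every $u\in(0,1)$ and every $\eps>0$, there are $\rho$ and arbitrarily large $m$ such that
\[
F_m(u)\ge f-\frac s2b-\eps,\qquad \E I_\mu(L^u_{\ge\rho};R^u_{\ge\rho})\le\eps .
\]
\end{proposition}

\begin{proof}
The first inequality holds for all large $m$, by Lemma~\ref{lem:limit} and $F_m(u)\ge F_m(1)$.

Fatou's lemma, applied on every subinterval, gives $\liminf_m(-F_m'(u))\le-F'(u)$ for almost every $u$. Fix such a $u$ for which Lemma~\ref{lem:deriv} also holds. By \eqref{eq:russo} and \eqref{eq:sandwich}, along a subsequence of $m$,
\begin{equation}\label{eq:L1}
I_\mu(L^u;R^u)\longrightarrow I_\lambda(L^u;R^u)\quad\text{in }L^1 .
\end{equation}

Drop the superscript $u$. The set $L_{\ge\rho}\cup R_{\ge\rho}$ is a finite union of branches $L'$. Let $R'$ be the complement of $L'$ in the joined component. Replacing each $L'$ by $L'_{\le r}$, one at a time, gives for $m\ge\rho+r$
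\[
I_\mu(L_{\ge\rho};R_{\ge\rho})\le I_\lambda(L_{\ge\rho};R_{\ge\rho})+\sum_{L'}I_\mu(L';R'\mid L'_{\le r}),
\]
because $\mu$ and $\lambda$ agree within distance $m$ of any edge. Moreover,
\[
I_\mu(L';R'\mid L'_{\le r})\le I_\mu(L';R')-I_\lambda(L'_{\le r};R'_{\le r}).
\]
By \eqref{eq:L1} and mass transport, the right side tends to $0$ in probability when $m\to\infty$ and then $r\to\infty$. The variables $I_\mu(L_{\ge\rho};R_{\ge\rho})$ are at most $I_\mu(L;R)$, so they are uniformly integrable by \eqref{eq:L1}. Hence, along the subsequence,
\[
\limsup_m\E I_\mu(L_{\ge\rho};R_{\ge\rho})\le\E I_\lambda(L_{\ge\rho};R_{\ge\rho}).
\]
By \eqref{eq:tail}, this is less than $\eps$ for large $\rho$.
\end{proof}

\section{A Local Sampler with Nearly Full Entropy}

\begin{proposition}\label{prop:sampler}
Assume $\cJ(\cG)=b$. For every $\eps>0$ and $\rho_0$ there is a local algorithm, which reads the labelled tree and outputs a new labelling $W$, with the following properties.
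\begin{enumerate}
\item[(a)] On the ball of radius $\rho_0$ around $o$, the expected total variation distance between $\lambda$ and the law of $W$ given $(T,\sigma)$ is at most $\eps$.
\item[(b)] When it is run on $(G^1,\sigma_n)$, we have $H(W\mid G^1,\sigma_n)\ge n(f-\frac s2b-\eps)-o(n)$.
\end{enumerate}
If $\cG=\cS$, the algorithm reads only the shape.
\end{proposition}

\begin{proof}
Choose $u$ close to $1$. Then choose $\rho$ and $m\ge\rho_0$ by Proposition~\ref{prop:markov}, with an error much smaller than $\eps$. Put $r=\rho+m+2$. We will choose large constants $\Delta$, $\chi$, $N$ and $\rho_1$, in this order. Until the last step we allow the rules to depend on $\lambda$.

\medskip\noindent\emph{Step 1: the procedure.}
Colour the edges of $T^u$ independently and uniformly with $\chi$ colours. Discard each vertex within distance $2r$ of a vertex of degree greater than $\Delta$. Discard each edge that has a discarded endpoint, or that lies within distance $2r+2$ of another edge of its colour. Discards become arbitrarily rare as $\Delta$ and $\chi$ grow. A discarded vertex receives a fixed label.

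Each retained vertex $v$ has $N$ copies $(v,i)$. Each copy carries a value of the block $Y_v$, where blocks are taken in the components of $T^u$. Initially these values are independent, with their laws under $\mu$.

We insert the retained edges in $\chi$ rounds, one colour at a time. Inserting $vw$ means choosing a bijection between the copies of $v$ and the copies of $w$. At all times, the copies form an $N$-fold lift $\Gamma$ of the graph of inserted edges.

To insert $e=vw$, let $A\ni v$ and $B\ni w$ be the current components. Their \emph{shells} consist of the vertices at distance exactly $r$ from $v$ and from $w$ respectively. The vertices closer than this are \emph{inner}. Let $p$ be the joint law under $\mu$ of the blocks on the two shells, and let $p_0$ be the product of its two marginals. Put
\[
b_e=I(p),\qquad \eps_e=\|p-p_0\|_{TV}\le\sqrt{b_e/2},\qquad p_1=(p-p_0)_+/\eps_e .
\]
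Blocks on the shells involve only labels at depth at least $\rho$. So $b_e\le I_\mu(L^u_{\ge\rho};R^u_{\ge\rho})$, which is small in expectation.

Let $x_i$ and $y_i$ be the shell blocks in the components of $\Gamma$ through $(v,i)$ and $(w,i)$. The insertion has three parts.
\begin{enumerate}
\item[(i)] Independently for each $i$, join $(v,i)$ to $(w,i)$ with probability $\min\{1,p(x_i,y_i)/p_0(x_i,y_i)\}$. Call the other indices \emph{failed}.
\item[(ii)] Among the empirical laws that a bijection of the failed indices can give to the pairs $(x,y)$, fix one nearest to $p_1$. Join the failed copies by a uniform bijection with this law.
\item[(iii)] For each joined pair, redraw the inner blocks independently from their conditional law under $\mu$ given the shell blocks.
\end{enumerate}
Where a ratio or conditional law is undefined, use any fixed rule. Insertions in one round act on disjoint sets. The output $W_v$ is the label that the block of $(v,1)$ assigns to $v$.

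\medskip\noindent\emph{Step 2: the law of the output.}
Any finite part of the outcome is determined in a finite subtree, and there we may insert the edges one at a time. The lift over a component $A$ then consists of $N$ copies of $A$. We claim that the empirical law of their block configurations converges in probability, as $N\to\infty$, to the law of $(Y_v)_{v\in A}$ under $\mu$.

This holds initially. Suppose that it holds for $A$ and $B$. Their states are independent, and each is invariant under permutations of the index $i$. So the pairs $(x_i,y_i)$ have limiting law $p_0$. The pairs joined in (i) have limiting frequencies $\min(p,p_0)$. The failed pairs have frequencies $(p_0-p)_+$, which has the same marginals as $(p-p_0)_+$. After (ii), the shell pairs therefore have limiting law $p$.

Given the shell values, the pairing is uniform. So in the limit the other blocks of $A$ and of $B$ are independent given the shells, and each side has its law under $\mu$ given its own shell. By the Markov property, this is the correct conditional law for the blocks beyond the shells. Part (iii) gives the correct conditional law to the inner blocks. This proves the claim.

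The index $1$ fails at $e$ with probability $\eps_e+o(1)$. With probability close to $1$, all edges within distance $\rho_0$ of $o$ lie in $T^u$, are retained, and do not fail at index $1$. On that event $W$ agrees on this ball with the copy through $(o,1)$. Since $\mu=\lambda$ on the ball, (a) follows.

\medskip\noindent\emph{Step 3: the entropy.}
Consider the procedure on a finite graph, with arbitrary probability kernels in place of the rules above. We also discard vertices near short cycles. Condition on the graph, its labels and its colours. Let $Y$ be the collection of all blocks, let $\Pi_e$ be the bijection chosen at $e$, and let $Z_e=(x_i,y_i)_{i\le N}$.

In a given round the $\Pi_e$ are conditionally independent given $(Y,\Gamma)$. Revealing them lowers $H(Y\mid\Gamma)$ by at most $\sum_eI(\Pi_e;Z_e)$. In part (iii) the old inner blocks are erased, and the new ones are conditionally independent given the shells. By subadditivity, one round increases $H(Y\mid\Gamma)$ by at least
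\begin{equation}\label{eq:round}
\sum_e\Big(-I(\Pi_e;Z_e)+\sum_{i=1}^N\big[H(\text{new inner}_i\mid\text{shells}_i)-H(\text{old inner}_i\mid\text{shells}_i)\big]\Big).
\end{equation}
Each term depends only on a bounded neighbourhood of $e$. We evaluate it on the tree, with the rules of Step 1, as $N\to\infty$.

By Step 2 and the chain rule, the square bracket tends to
\[
-I_\mu(Y_v;Y_w)+b_e\ge-H_\lambda(Y_e).
\]
Let $h$ be the binary entropy function. The set of failed indices has entropy at most $N(h(\eps_e)+o(1))$. The bijection in (ii) is uniform on a fraction $\exp(-N\eps_eI(p_1)+o(N))$ of all bijections of the failed indices. Also,
\[
\eps_eI(p_1)\le\eps_e\KL(p_1\|p_0)\le\sum_{p>p_0}p\log\frac p{p_0}+\eps_e\log\frac1{\eps_e}\le b_e+\eps_e+\eps_e\log\frac1{\eps_e}.
\]
Hence
\[
\limsup_{N\to\infty}N^{-1}I(\Pi_e;Z_e)\le h(\eps_e)+b_e+\eps_e+\eps_e\log(1/\eps_e).
\]
The expectation of this bound tends to $0$ with $\E b_e$, independently of the size of the blocks.

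The initial entropy is $\sum_vNH_\lambda(Y_v)$, summed over retained vertices. Adding \eqref{eq:round} over the rounds, we obtain a lower bound for the final $H(Y\mid\Gamma)$ that is a sum of local terms. Its mean on the tree, per vertex and per copy, is at least $F_m(u)-\eps/4$.

We pass from blocks to labels. Let $W^{(i)}_v$ be the label that the block of $(v,i)$ assigns to $v$. If there is no discard within distance $m+1$ of $v$, then by Step 2 this block equals the restriction of these labels to the lifted ball, with probability tending to $1$. In all cases it has entropy at most $\log q$ times the size of the ball. As $m$ was fixed before $\Delta$, $\chi$ and $N$, the entropy of the blocks given these labels and $\Gamma$ is bounded by local terms of mean at most $\eps/4$ per vertex and per copy. Finally, symmetry of the copies gives
\[
H(W^{(1)},\dots,W^{(N)}\mid\Gamma)\le N\,H(W).
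\]

\medskip\noindent\emph{Step 4: making the rules local.}
The rules are finitely many probability kernels at each vertex and edge. They act on finite sets of bounded size, and they are measurable functions of the labelled, coloured tree. Replace each by its conditional expectation given the neighbourhood of radius $\rho_1$. This preserves the symmetry of the copies and gives a local algorithm. If $\cG=\cS$, the rules do not involve $\sigma$.

As $\rho_1\to\infty$ the new kernels converge in probability to the old ones. The law of the output on a ball, and each local term in Step 3, is a bounded continuous function of finitely many kernels. So (a) and the bounds on the means survive with an arbitrarily small loss. Since $(G^1,\sigma_n)$ converges locally to the tree, Step 3 and the bound on $F_m(u)$ give (b).
\end{proof}

\section{Proof of Theorem \ref{thm:nonrec}}

Fix $\eta>0$ and take $\cG=\cM$. Since $b=\cJ(\cM)$, there is a tail-measurable function $g$ of a rooted labelled tree, with finitely many values, such that
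\[
I(g(L);g(R))\ge b-\eta .
\]
Let $\hat g$ be a local function that equals $g$ with probability close to $1$ under $\nu_t$. Let $W$ be the output of Proposition~\ref{prop:sampler}, with $\rho_0$ large and $\eps\le\eta$ small.

A labelling $\sigma'$ drawn from $\lambda$ has law $\nu_t$. It satisfies $g(T,\sigma')=g(T,\sigma)$ almost surely, because $\lambda$ conditions on the tail. By (a), $\hat g(T,W)=g(T,\sigma)$ with probability close to $1$. This remains true at an endpoint of a typical closed edge, since weighting the root by its closed degree is an integrable change of measure.

The open clusters at the ends of a closed edge have the law of $(L,R)$. The seeds are independent, so empirical averages of local functions concentrate. Thus the pairs of values of $\hat g(G^1,W)$ on closed edges have a limiting law $p$, and we can arrange that $I(p)\ge b-2\eta$. Lemma~\ref{lem:closed} gives
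\begin{equation}\label{eq:lower}
I(W;\sigma_n\mid G^1)\ge n\,\frac{D-s}2\,(b-2\eta)-o(n).
\end{equation}

By (a), we can also arrange that the local statistics of $(G^1,W)$ lie with high probability in the neighbourhood given by Lemma~\ref{lem:count}. That lemma and (b) give
\begin{align}
I(W;\sigma_n\mid G^1)&=H(W\mid G^1)-H(W\mid G^1,\sigma_n)\notag\\
&\le n(f+\eta)-n\Big(f-\frac s2b-\eta\Big)+o(n)=n\Big(\frac s2b+2\eta\Big)+o(n).\label{eq:upper}
\end{align}
Compare \eqref{eq:lower} with \eqref{eq:upper} and let $\eta\to0$. We get $(D-2s)b\le0$. If $t<1/2$, then $D-2s>0$, and so $b=0$. \qed

\section{Algorithms and Detection}

\subsection{Proof of Theorem \ref{thm:local}}

If $t<1/2$, then $b=0=\cJ(\cS)$ by Theorem~\ref{thm:nonrec}. Apply Proposition~\ref{prop:sampler} with $\cG=\cS$, treating the marks as seeds. The algorithm reads only the shape, and its output is close to $\nu_t$ on any prescribed ball.

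If $t=1/2$, first delete each edge with a small probability. Then run the algorithm for the resulting $t'<1/2$ on each component. The output converges to $\nu_{1/2}$ as $t'\uparrow1/2$ and the error of the algorithm tends to $0$. \qed

\subsection{Proof of Theorem \ref{thm:half}}

We first transfer realizability to Erd\H{o}s--R\'enyi graphs. Call a graph \emph{tame} if the sum of its squared degrees is at most $Cn$. For a large constant $C$, the graph $G(n,D/n)$ is tame with high probability. Given its degrees, it has the law of the configuration model conditioned to be simple. For tame degrees, this conditioning has probability bounded below \citep{Jan}. Choosing the best degree sequence, we obtain the following criterion.

\begin{quote}
$(\ast)$ Let $\nu$ be a law on labelled Poisson$(D)$ trees, and let $U_n$ shrink to $\nu$. Suppose that, along a subsequence, $G(n,D/n)$ is tame and has a labelling with statistics in $U_n$ with probability at least $e^{-o(n)}$. Then $\nu$ is realizable.
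\end{quote}

Take $D=2d$. Pass to a subsequence along which a labelling with frequencies within $\eps/2$ of $(\alpha,\beta)$ exists with probability bounded below. Given that it exists, its local statistics are tight, so they converge in distribution along a further subsequence. Let $\nu$ be in the support of the limit. Every neighbourhood of $\nu$ is attained with probability bounded below, so $\nu$ is realizable by $(\ast)$ and a diagonal argument. Its frequencies are within $\eps/2$ of $(\alpha,\beta)$.

The law $\nu_{1/2}$ has the same frequencies as $\nu$, and it lives on the Poisson$(d)$ tree. Theorem~\ref{thm:local} gives a local algorithm whose frequencies on this tree are within $3\eps/4$ of $(\alpha,\beta)$. On $G(n,d/n)$, its frequencies converge to these values in probability.

Suppose that the statement held with a constant $c<2$. By \citet{Fri}, $G(n,cd/n)$ has independent sets of density $(2+o_d(1))\log d/(cd)$. So a local algorithm would find a set of this density in $G(n,d/n)$ that spans an arbitrarily small fraction of the edges. Removing the endpoints of those edges is a local operation and leaves an independent set. For large $d$ this contradicts the bound $(1+o_d(1))\log d/d$ of \citet{RV}. \qed

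\medskip
The same example shows that $1/2$ cannot be increased in Theorem~\ref{thm:nonrec}. Indeed, the proof of Theorem~\ref{thm:local} works at any $t<1$ for which $b=0$.

\subsection{Proof of Theorem \ref{thm:sbm}}\label{sec:sbm}

Let $\nu$ be the broadcasting process on the Poisson$(D)$ tree, and suppose that it is realizable. With $t=d/D<1/2$, the law $\nu_t$ is the broadcasting process on the Poisson$(d)$ tree. By Theorem~\ref{thm:nonrec}, $\cM_L$ and $\cM_R$ are independent.

For a branch, let $\phi(a)$ be the conditional probability given $\cM$ that its root has label $a$, divided by $\pi_a$. Put $\psi=\mathbf M\phi-1$. On the event that the root of $R$ has a child, let $L'$ be the branch at one of its children, chosen uniformly. Then $L$ and $L'$ are attached to a common vertex, and their tails are independent. By Bayes' rule, the joint density of these tails with respect to $P\otimes P$ is
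\[
\sum_a\pi_a(1+\psi(a))(1+\psi'(a))=1+\langle\psi,\psi'\rangle_\pi .
\]
So $\langle\psi,\psi'\rangle_\pi=0$ almost surely for independent copies $\psi$ and $\psi'$. Taking the expectation of the square gives $\E[\psi\otimes\psi]=0$, and hence $\psi=0$. The conditional law of the root label given the tail is proportional to $\pi_a\prod_i(1+\psi_i(a))$, so it equals $\pi$. By the Markov property and backward martingale convergence, reconstruction is not solvable on the Poisson$(d)$ tree. This is a contradiction.

Thus $\nu$ is not realizable. By $(\ast)$ and a diagonal argument, there is a neighbourhood $U$ of $\nu$ such that the event
\[
\{\text{the graph is tame and has a labelling with local statistics in }U\}
\]
has probability $e^{-\Omega(n)}$ under $G(n,D/n)$. The block model is tame with high probability, and with its planted labels it converges locally in probability to $\nu$. So the same event has probability tending to $1$ under the block model. This is the required test. \qed

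\end{document}
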